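\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,hyperref}
\allowdisplaybreaks
\hypersetup{hidelinks}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rer}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}{Problem}
\newtheorem{lemma}[thm]{Lemma}
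\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Margulis measures with uniform projection]{Margulis measures with uniform projection\\ near hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok, Knieper and Weiss conjectured that the Margulis measure of a closed negatively curved manifold equals the Liouville measure as soon as its projection to the manifold is the normalized volume. This is known for surfaces. We prove it in every dimension $n\ge3$, for all metrics in a smooth neighborhood of a real hyperbolic metric. Equivalently, a metric in this neighborhood which is critical for the topological entropy within its own conformal class has constant curvature.

The hypothesis is one scalar equation for the metric, and its linearization vanishes on all transverse traceless tensors. The rigidity comes from the second variation of the projection, which we show is never smooth in these directions. The proof turns this variation into the square of a wave by means of complexified Poisson kernels.

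We also obtain a stability estimate with an almost optimal exponent, and the same rigidity for the equilibrium states of small smooth reversible potentials on hyperbolic manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
Let $(\M,g)$ be a closed connected Riemannian manifold of dimension $n$ and of negative curvature. Its geodesic flow has two distinguished invariant probability measures: the Liouville measure, and the Margulis measure $\mu_g$, which is the measure of maximal entropy. Let $\Pi$ be the projection from the unit tangent bundle to $\M$, and let $d\Vol_g$ be the volume normalized to have mass $1$. Following Han \cite{Han}, a measure $\mu$ is said to have uniform projection if $\Pi_*\mu=d\Vol_g$. The Liouville measure always has this property.

\begin{prob}[Margulis measures with uniform projection]\label{prob:KKW}
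Suppose that
\begin{equation}\label{eq:UP}
\Pi_*\mu_g=d\Vol_g.
\end{equation}
Must $\mu_g$ be the Liouville measure?
\end{prob}

Long closed geodesics equidistribute with respect to $\mu_g$. So the problem asks whether closed geodesics which are uniformly distributed in position are also uniformly distributed in direction. Katok--Knieper--Weiss \cite{KKW} conjectured in 1991 that they are. They were led to \eqref{eq:UP} by their formula for the derivative of the topological entropy, which gives
\begin{equation}\label{eq:KKW}
\frac{d}{ds}\Big|_{s=0}h_{\rm top}\left(e^{2sf}g\right)=-h_{\rm top}(g)\int_\M f\,d\Pi_*\mu_g\quad\text{for }f\in C^\infty(\M).
\end{equation}
Thus, \eqref{eq:UP} holds exactly when $g$ is a critical point of $h_{\rm top}$ among the conformal metrics of the same volume. On surfaces, they showed that the critical points have constant curvature. They also proposed a stronger conjecture, in which $\mu_g$ is replaced by an arbitrary invariant probability measure.

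Flaminio \cite{F1} and Sutton \cite{Su} studied related questions on spheres. Recently, Han \cite{Han} proved the stronger conjecture for surfaces, using holomorphic functions on the transport twistor space. In dimensions $n\ge3$, he obtained a lower bound for the entropy of a measure with uniform projection. To our knowledge, Problem \ref{prob:KKW} has not been solved for any open set of metrics in these dimensions.

Much more is known once $\mu_g$ is assumed to be the Liouville measure. Katok's entropy conjecture asserts that $g$ is then locally symmetric, and Katok \cite{K} proved it for surfaces. In higher dimensions, Flaminio \cite{F2} treated paths of metrics through a real hyperbolic metric, and Humbert \cite{Hu} treated neighborhoods of the real and complex hyperbolic metrics. A proof in general is given in a recent preprint of OpenAI \cite{OAI}. Besson--Courtois--Gallot \cite{BCG} showed that, for $n\ge3$, a locally symmetric metric is the unique global minimum of $h_{\rm top}$ at fixed volume, up to isometry. None of these results applies under the hypothesis \eqref{eq:UP} alone.

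There is a reason to doubt the conjecture when $n\ge3$. The condition \eqref{eq:UP} is a single scalar equation, with one unknown function in each conformal class. As in the Yamabe problem, one would expect a solution in every conformal class near a hyperbolic one. The linearized equation supports this expectation.

\begin{ex}
Let $g_0$ be hyperbolic, that is, of constant curvature $-1$. Let $S\ne0$ be a transverse traceless tensor: a symmetric $2$-tensor with zero trace and zero divergence. For $n\ge3$, these tensors form an infinite-dimensional space \cite{BEM}. The metrics $g_0+tS$ satisfy \eqref{eq:UP} up to an error $O(t^2)$, although their distance to the metrics of constant curvature is of order $|t|$. See Section \ref{sec:sharp}.
\end{ex}

Our main theorem shows that none of these infinitesimal solutions is realized, and that the conjecture holds near $g_0$.

\begin{thm}[Margulis measures with uniform projection]\label{thm:main}
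Let $(\M,g_0)$ be a closed connected hyperbolic manifold of dimension $n\ge3$. There are $N\ge1$ and $\ve_0>0$ such that, for every smooth metric $g$ with $\|g-g_0\|_{C^N}<\ve_0$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\mu_g$ has uniform projection.
\item $g$ is a critical point of $h_{\rm top}$ among the conformal metrics of the same volume.
\item $\mu_g$ is the Liouville measure.
\item $g$ is isometric to a constant multiple of $g_0$.
\end{enumerate}
\end{thm}

\begin{rmk}[Outline of the proof]
The Margulis measure is obtained from the Liouville measure by weighting the orbits with a small potential $F$, which is given to first order by the Ricci tensor. We expand $\Pi_*\mu_g$ to second order. The term which is linear in $F$ is a smooth function on $\M$. So under \eqref{eq:UP}, the quadratic term is smooth too, up to an error of higher order. We show that this forces the variance of $F$ to be negligible.

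The quadratic term is essentially the square of the integral of $F$ along a geodesic. At high frequency, this integral has the form $A(\xi)+A(\eta)$, where $\xi$ and $\eta$ are the endpoints of the geodesic and $A$ is rough. The projection averages $A(\xi)A(\eta)$ over all the geodesics through a point, and the difficulty is to exclude cancellation in this average. We use test functions whose integrals along geodesics factor as $k(\xi)k(\eta)$, where $k$ is a Poisson kernel with a complex pole. The result is the square $(\int kA)^2$. As the test function is moved around $\M$, the $L^1$ norm of this square is the squared $L^2$ norm of $\int kA$, which the spectral theorem computes. At frequency $\lambda$, it is at least of order $\lambda^{n-2}\Var(F)$. A smooth function contributes only $O(\lambda^{(n-2)/2})$. The gap between these two powers is where $n\ge3$ is used.
\end{rmk}

Several ingredients are borrowed. The combination of a Taylor expansion, a coercive estimate and interpolation is the scheme of Guillarmou--Lefeuvre \cite{GL} and Guillarmou--Knieper--Lefeuvre \cite{GKL}, which is also used in \cite{Hu}. The passage from the unstable Jacobian to the linearized Einstein equation goes back to \cite{F2}. Analytic continuation was applied to products of eigenfunctions by Sarnak \cite{Sa} and Bernstein--Reznikov \cite{BR}. The factorization in Lemma \ref{lemma:factor} is Feynman's parameter formula, and it is familiar from geodesic Witten diagrams \cite{HKPS}. The new step is Proposition \ref{prop:rough}, together with its use as a replacement for the injectivity of the linearized equation.

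\subsection{Stability}
The proof only uses that the projection is smooth. For a distribution $\nu$ on $\M$, write
\[\|\nu\|_*=\sup\left\{|\nu(f)|:f\in C^\infty(\M),\ \|f\|_{C^2}\le1\right\}.\]

\begin{thm}[Distance to the smooth measures]\label{thm:stable}
Let $(\M,g_0)$ be as in Theorem \ref{thm:main}. Given $m\ge2$ and $\theta>0$, there is $N$ with the following property. For every $\Lambda\ge1$, there are $\ve_0,C>0$ such that, if $g$ is a smooth metric and $\rho$ is a function with
\[\|g-g_0\|_{C^N}<\ve_0\quad\text{and}\quad\|\rho\|_{C^N}\le\Lambda,\]
then for some diffeomorphism $\psi$ of $\M$ and some $c>0$,
\[\left\|c\,\psi^*g-g_0\right\|_{C^m}^{2+\theta}\le C\left\|\Pi_*\mu_g-\rho\,d\Vol_g\right\|_*.\]
\end{thm}

By the Example, the exponent $2+\theta$ cannot be replaced by a number less than $2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:stable} with $\rho=1$ gives (i)$\Rightarrow$(iv). The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(i) are classical, and (i)$\Leftrightarrow$(ii) follows from \eqref{eq:KKW}.
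\end{proof}

\subsection{Equilibrium states}
We can also keep the metric $g_0$ and vary the measure. A function $F$ on the unit tangent bundle $S\M$ of $g_0$ is called even if $F(-v)=F(v)$. Let $\nu_F$ be its equilibrium state. Its variance $\Var(F)$, defined in \eqref{eq:cov}, vanishes if and only if $F$ is cohomologous to a constant, that is, if and only if $\nu_F$ is the Liouville measure \cite{PP}.

\begin{thm}[Equilibrium states with uniform projection]\label{thm:Gibbs}
Let $(\M,g_0)$ be as in Theorem \ref{thm:main}, and let $\theta>0$. There are $N$ and $\ve_0,C>0$ such that every even real $F\in C^\infty(S\M)$ with $\|F\|_{C^N}<\ve_0$ satisfies
\[\Var(F)^{1+\theta}\le C\left\|\Pi_*\nu_F-d\Vol_{g_0}\right\|_*.\]
In particular, $\nu_F$ has uniform projection only if it is the Liouville measure.
\end{thm}

\begin{rmk}[What is not proved]
These theorems are local, and the neighborhoods depend on $(\M,g_0)$. We do not solve Problem \ref{prob:KKW} for metrics far from constant curvature. The factorization is special to the real hyperbolic space, so the other locally symmetric spaces are not covered. We make no claim about arbitrary invariant measures.
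\end{rmk}

\subsection*{Organization of the paper}
The quadratic term is defined in Section \ref{sec:quadratic}, and Section \ref{sec:rough} shows that its projection is not smooth. Theorems \ref{thm:stable} and \ref{thm:Gibbs} are deduced in Sections \ref{sec:Margulis} and \ref{sec:Gibbs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The quadratic term}\label{sec:quadratic}
In Sections \ref{sec:quadratic} and \ref{sec:rough}, the metric is $g_0$. Put
\[d=n-1\ge2\quad\text{and}\quad\beta=\frac{d-1}2\ge\frac12.\]
Let $a_t$ be the geodesic flow on $S\M$, with generator $X$. Let $\av\Phi$ be the mean of $\Phi$ for the Liouville measure. Functions on $\M$ are also regarded as functions on $S\M$, and as distributions on $\M$ by means of $d\Vol_{g_0}$. For real H\"older functions on $S\M$, set
\begin{equation}\label{eq:cov}
\Cov(\Phi,\Phi')=\int_\R\left(\av{\Phi\cdot\Phi'\circ a_t}-\av\Phi\av{\Phi'}\right)dt\quad\text{and}\quad\Var(\Phi)=\Cov(\Phi,\Phi).
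\end{equation}
The integral converges by exponential mixing. The constants implicit in $\lesssim$ may depend on $(\M,g_0)$ and on fixed parameters, but never on $\lambda$ or $\ve$ below.

\subsection{Frequencies along horospheres}
Let $\Hb=\{(p,h):p\in\R^d,\ h>0\}$ be the upper half-space, let $G$ be its isometry group, and write $\M=\Gamma\backslash\Hb$. Fix an orthonormal frame at $o=(0,1)$ whose first vector points downward. This identifies $G$ with the frame bundle of $\Hb$, and $Y=\Gamma\backslash G$ with that of $\M$. We equip $Y$ with the Haar probability measure, and lift functions on $S\M$ to $Y$.

Let $u_\xi\in G$ be the translation by $\xi\in\R^d$, and let $m_h\in G$ be the dilation by $h>0$. On $L^2(Y)$, define the unitary operators $M_h$ and the commuting self-adjoint operators $D=(D_1,\dots,D_d)$ by
\[M_h\Phi(x)=\Phi(xm_h)\quad\text{and}\quad e^{i\xi\cdot D}\Phi(x)=\Phi(xu_\xi).\]
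Right multiplication by $m_{e^{-t}}$ is the frame flow, so $\Phi\circ a_t=M_{e^{-t}}\Phi$. Since $u_\xi m_h=m_hu_{\xi/h}$, every Borel function $\sigma$ on $\R^d$ satisfies
\begin{equation}\label{eq:scale}
\sigma(D)M_h=M_h\,\sigma(D/h).
\end{equation}
If $\kappa\in L^1(\R^d)$ and $\hat\kappa(\omega)=\int e^{i\xi\cdot\omega}\kappa(\xi)\,d\xi$, then $\hat\kappa(D)\Phi(x)=\int\kappa(\xi)\Phi(xu_\xi)\,d\xi$.

Fix a smooth radial probability density $\phi$ supported in the unit ball of $\R^d$. We use the effective equidistribution of horospheres, see Kleinbock--Margulis \cite{KM}: there is $b\in(0,1]$ such that
\begin{equation}\label{eq:equi}
\sup_Y\left|\hat\phi(sD)\Phi-\av\Phi\right|\lesssim s^{-b}\|\Phi\|_{C^1}\quad\text{for }\Phi\in C^1(S\M)\text{ and }s\ge1.
\end{equation}
(The usual statement has a higher norm of $\Phi$. Mollifying $\Phi$ gives \eqref{eq:equi} with a smaller $b$.) Since $\hat\phi\ge\frac12$ on the unit ball, it follows that
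\begin{equation}\label{eq:low}
\left\|\one_{[0,s]}(|D|)\Phi\right\|_{L^2}\lesssim s^b\|\Phi\|_{C^1}\quad\text{for }s>0\text{ and }\Phi\in C^1(S\M)\text{ with }\av\Phi=0.
\end{equation}
The variance can be read from a single band of frequencies.

\begin{lemma}[The variance in one band]\label{lemma:band}
Let $F\in C^1(S\M)$ be real, with $\av F=0$ and $\|F\|_{C^1}\le1$. Then for $0<s\le1$,
\[\left\|\one_{[1,e]}(|D|)\int_s^{1/s}M_hF\,\frac{dh}h\right\|_{L^2}^2=\Var(F)+O\left(s^b\right).\]
\end{lemma}

\begin{proof}
Write $P=\one_{[1,e]}(|D|)$. By \eqref{eq:scale} and \eqref{eq:low},
\[\|PM_hF\|_{L^2}=\left\|\one_{[h,eh]}(|D|)F\right\|_{L^2}\lesssim\min\left\{h^b,h^{-1}\right\}.\]
So we may integrate over all $h>0$, at the cost of $O(s^b)$. The square of the norm is then
\[\iint\left(PM_hF,PM_{hr}F\right)_{L^2}\frac{dh}h\frac{dr}r=\iint\left(\one_{[h,eh]}(|D|)F,M_rF\right)_{L^2}\frac{dh}h\frac{dr}r.\]
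For $\omega\ne0$, the integral of $\one_{[h,eh]}(|\omega|)$ against $dh/h$ equals $1$. By \eqref{eq:low}, $F$ has no component in the kernel of $|D|$. Hence, the double integral is $\int(F,M_rF)_{L^2}\,dr/r=\Var(F)$.
\end{proof}

\subsection{Definition of the quadratic term}
We call $(F,E)$ an admissible pair if
\begin{itemize}
\item $F\in C^\infty(S\M)$ is real and even, and $\av F=0$;
\item $E(v)$ is a symmetric endomorphism of $v^\perp$ which depends smoothly on $v\in S\M$, and $E(-v)=E(v)$.
\end{itemize}
We also regard $E$ as a matrix-valued function on $Y$. Write $F_t=F\circ a_t$. Let $E_t(v)$ be the parallel transport of $E(a_tv)$ back to $v^\perp$. Define
\[G_{s,t}=F_sF_t-\frac14e^{-2|s-t|}\tr(E_sE_t)\]
and
\begin{equation}\label{eq:Q}
Q(\psi)=\frac12\iint_{\R^2}\big\langle\psi\cdot\left(G_{s,t}-\av{G_{s,t}}\right)\big\rangle\,dsdt.
\end{equation}
We shall see in Lemma \ref{lemma:expansion} that $Q$ is the second-order term of the Margulis measure.

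\begin{lemma}[Convergence]\label{lemma:conv}
There is $b_1>0$ with the following property. Suppose that $\|F\|_{C^1}+\|E\|_{C^1}\le1$, and let $\psi\in W^{1,1}(S\M)$. Then the integrand in \eqref{eq:Q} is
\[O\left(e^{-b_1\max\{|s|,|t|\}}\|\psi\|_{W^{1,1}}\right).\]
Consequently, $Q$ is bounded on $W^{1,1}(S\M)$, and $Q(\psi\circ a_t)=Q(\psi)$ for $t\in\R$.
\end{lemma}

\begin{proof}
Let $\av\Phi=0$, $t\ge0$ and $e^{-t}\le r\le1$. Split a function $\Theta$ into $\hat\phi(rD)\Theta$ and a remainder of $L^1$ norm $O(r\|D\Theta\|_{L^1})$. Moving $\hat\phi(rD)$ to the other factor and using \eqref{eq:scale} and \eqref{eq:equi}, we get
\begin{equation}\label{eq:basic}
\left|\av{\Theta\cdot\Phi\circ a_t}\right|\lesssim\left(r\|D\Theta\|_{L^1}+\left(re^t\right)^{-b}\|\Theta\|_{L^1}\right)\|\Phi\|_{C^1}.
\end{equation}
By the symmetry in $(s,t)$ and the reversal $v\mapsto-v$, we may assume that $|s|\le t$. Normalize $\|\psi\|_{W^{1,1}}=1$.

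Suppose that $s\le(1-b/8)t$. Apply \eqref{eq:basic} with $\Phi=F$ and $r=e^{-(1-b/16)t}$, first to $\Theta=\psi F_s$ and then to $\Theta=F_s$. In both cases, $\|D\Theta\|_{L^1}\lesssim1+e^s$. So the terms containing $F$ are $O(e^{-b^2t/16})$.

Suppose that $s>(1-b/8)t$. Apply \eqref{eq:basic} at time $s$, with $\Theta=\psi$, $r=e^{-s/2}$ and $\Phi=FF_{t-s}-\av{FF_{t-s}}$. Since $\|\Phi\|_{C^1}\lesssim e^{t-s}$, the same terms are $O(e^{bt/8-bs/2})=O(e^{-bt/4})$.

For the terms containing $E$, take $\Theta=\psi$ and $r=e^{-t/2}$, and let $\Phi$ be $\tr(E_{s-t}E)$ minus its mean. Again $\|\Phi\|_{C^1}\lesssim e^{t-s}$, and the factor $e^{-2(t-s)}$ absorbs this growth. So these terms are $O(e^{-bt/2})$. The invariance of $Q$ follows by translating $(s,t)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Roughness of the projection}\label{sec:rough}
Let $\Pi_*Q$ be the restriction of $Q$ to the functions on $\M$. Fix $\ell=4n$ and $\delta=b/64$. This section proves the main estimate of the paper.

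\begin{prop}[The quadratic term is not smooth]\label{prop:rough}
Let $(F,E)$ be admissible, with $\|F\|_{C^\ell}+\|E\|_{C^\ell}\le1$. Suppose that $\Pi_*Q=q+\Rc$, where $q\in C^\ell(\M)$. Then for all $\lambda\ge\lambda_0(\M,g_0)$,
\[\Var(F)\lesssim\lambda^{-\delta}\left(1+\|q\|_{C^\ell}\right)+\lambda^{2n}\|\Rc\|_*.\]
In particular, $\Pi_*Q\in C^\ell(\M)$ only if $\Var(F)=0$.
\end{prop}

\subsection{Complexified Poisson kernels}
Let $\lambda$ be large. Put $y=\lambda^{-1}+i$, and define
\[f(p,h)=\left(\frac h{|p|^2+h^2+y^2}\right)^{2d}\quad\text{on }\Hb,\qquad k(\xi)=\left(|\xi|^2+y^2\right)^{-d}\quad\text{on }\R^d.\]
For large $\lambda$, the function $f$ concentrates near the totally geodesic hemisphere $|p|^2+h^2=1$. Since $|s+y^2|\gtrsim\lambda^{-1}(1+s)$ for $s\ge0$, we have, with hyperbolic derivatives,
\begin{equation}\label{eq:decay}
\left|\nabla^jf\right|\lesssim\lambda^{2d+j}e^{-2d\dist(o,\cdot)}\quad\text{for }j\le2,\qquad|k(\xi)|\lesssim\lambda^d(1+|\xi|)^{-2d}.
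\end{equation}
Balls of radius $r$ in $\Hb$ have volume $O(e^{dr})$. So for $x\in Y$, the sum
\[f_x=\sum_{\gamma\in\Gamma}f\circ x^{-1}\circ\gamma\]
is a smooth function on $\M$, and
\begin{equation}\label{eq:fx}
\|f_x\|_{C^2}\lesssim\lambda^{2n}.
\end{equation}
These are our test functions. For $\xi\ne\eta$ in $\R^d$, let $If(\xi,\eta)$ be the integral of $f$ along the geodesic from $\eta$ to $\xi$.

\begin{lemma}[Factorization]\label{lemma:factor}
There is $c_d>0$ such that $If(\xi,\eta)=c_d|\xi-\eta|^{2d}k(\xi)k(\eta)$.
\end{lemma}

\begin{proof}
Feynman's formula states that
\begin{equation}\label{eq:Feynman}
\int_0^1\frac{(a(1-a))^{d-1}\,da}{\left((1-a)z_0+az_1\right)^{2d}}=\frac{((d-1)!)^2}{(2d-1)!}\,z_0^{-d}z_1^{-d}.
\end{equation}
It holds for $z_0,z_1>0$, and by analytic continuation for $z_0,z_1$ in the upper half-plane. Parametrize the geodesic by
\[p=(1-a)\xi+a\eta\quad\text{and}\quad h^2=a(1-a)|\xi-\eta|^2,\quad\text{where }0<a<1.\]
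The length element is $da/(2a(1-a))$, and $|p|^2+h^2=(1-a)|\xi|^2+a|\eta|^2$. Now take $z_0=|\xi|^2+y^2$ and $z_1=|\eta|^2+y^2$.
\end{proof}

For $\Rer\zeta>0$ and an integer $j\ge d$, the Fourier transform of $(|\xi|^2+\zeta^2)^{-j}$ is
\[c_{j,d}\left(|\omega|/\zeta\right)^{j-d/2}K_{j-d/2}\left(\zeta|\omega|\right),\]
where $c_{j,d}>0$ and $K_\nu$ is the modified Bessel function. Recall that $z^\nu K_\nu(z)$ is bounded near $0$ for $\nu>0$, and that $K_\nu(z)\sim\sqrt{\pi/(2z)}\,e^{-z}$ as $z\to\infty$, uniformly in $\Rer z\ge0$. The case $j=d$ gives
\begin{equation}\label{eq:khat}
|\hat k(\omega)|\lesssim(1+|\omega|)^\beta e^{-|\omega|/\lambda}\quad\text{for all }\omega,\qquad|\hat k(\omega)|\gtrsim\lambda^\beta\quad\text{for }\lambda\le|\omega|\le e\lambda.
\end{equation}
For $0\le s\le\frac14$, the root $\zeta$ of $\zeta^2=y^2+s$ with $\Rer\zeta>0$ satisfies $\frac12\le|\zeta|\le2$ and $\Rer\zeta\gtrsim\lambda^{-1}$. So the case $j=2d$ shows that
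\begin{equation}\label{eq:kappa}
\kappa_s(\xi)=\left(|\xi|^2+y^2+s\right)^{-2d}\quad\text{satisfies}\quad|\hat\kappa_s(\omega)|\lesssim\min\{\lambda,1+|\omega|\}^{d+\beta}.
\end{equation}

\begin{lemma}[Smooth functions]\label{lemma:smooth}
For $q\in C^\ell(\M)$, the function $x\mapsto\int_\M qf_x\,d\Vol_{g_0}$ has norm $O(\lambda^\beta\|q\|_{C^\ell})$ in $L^2(Y)$.
\end{lemma}

\begin{proof}
Normalize $\|q\|_{C^\ell}=1$. After unfolding, the function is a constant multiple of
\[\int_0^\infty\int_{\R^d}q(xu_pm_h)\left(|p|^2+h^2+y^2\right)^{-2d}h^d\,dp\frac{dh}h.\]
Use a fixed smooth partition of unity to separate $h\le\frac12$ from $h\ge\frac14$. By \eqref{eq:scale} and \eqref{eq:kappa}, the first part has norm at most
\[\int_0^{1/2}h^d\left\|\hat\kappa_{h^2}(D)M_hq\right\|_{L^2}\frac{dh}h\lesssim\int_0^{1/2}h^d\min\left\{\lambda,h^{-1}\right\}^{d+\beta}\frac{dh}h\lesssim\lambda^\beta.\]
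In the second part, cut out a fixed compact neighborhood of $\{|p|^2+h^2=1,\ h\ge\frac14\}$. Outside it, $|f|\lesssim e^{-2d\dist(o,\cdot)}$, which contributes $O(1)$. Inside it, use $s=|p|^2+h^2$ as a coordinate and integrate by parts $2d$ times in $s$. This replaces $(s+y^2)^{-2d}$ by $\log(s+y^2)$, which is bounded in $L^1_{\rm loc}$ uniformly in $\lambda$. So this contribution is also $O(1)$.
\end{proof}

\subsection{Passage to the boundary}
Let $\iota\in G$ be the inversion in the unit sphere, and put $\bar u_\zeta=\iota u_\zeta\iota$. For $\xi\ne\eta$ and $r=|\xi-\eta|$, consider the frame
\begin{equation}\label{eq:frame}
\gamma(\xi,\eta,t)=u_\xi\,\bar u_{(\eta-\xi)/r^2}\,m_{re^{-t}}=u_\xi\,m_{re^{-t}}\,\bar u_{e^{-t}(\eta-\xi)/r}.
\end{equation}
The first expression shows that it is a parallel frame along the geodesic from $\eta$ to $\xi$. Its base point has height $r/(2\cosh t)$, so $t$ is the time from the highest point. In the coordinates $(\xi,\eta,t)$, the Liouville measure of $S\Hb$ is a constant multiple of $r^{-2d}\,d\xi d\eta dt$. Since $F$ is even,
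\begin{equation}\label{eq:flip}
F(x\gamma(\xi,\eta,-t))=F(x\gamma(\eta,\xi,t)).
\end{equation}
The same holds for the matrix $E$, up to conjugation by an orthogonal matrix which is a smooth function of $(\eta-\xi)/r$.

Fix a smooth probability density $\chi$ supported in $[-1,1]$. Let $T=K\log\lambda$, where $K\ge5$ is a large constant. For $|\tau|\le1$, define
\[\Gc_\tau(x;\xi,\eta)=\iint_{[-T,T]^2}G_{s,t}\left(x\gamma(\xi,\eta,\tau)\right)dsdt.\]
Then
\begin{equation}\label{eq:Gc}
|\Gc_\tau|\lesssim T^2\quad\text{and}\quad\Gc_\tau(x;\xi,\eta)=\Gc_\tau(xu_\xi;0,\eta-\xi).
\end{equation}

\begin{lemma}[Boundary formula]\label{lemma:boundary}
There is $c_0=c_0(\M,g_0)>0$ such that, uniformly in $x\in Y$,
\[Q(f_x)=c_0\int\chi(\tau)\iint k(\xi)k(\eta)\,\Gc_\tau(x;\xi,\eta)\,d\xi d\eta\,d\tau+O\left(T^2\right).\]
\end{lemma}

\begin{proof}
For $\psi\in W^{1,1}(S\Hb)$, define $\psi_x$ by the same sum as $f_x$. Then $\|\psi_x\|_{W^{1,1}}\lesssim\|\psi\|_{W^{1,1}}$. By Lemma \ref{lemma:conv}, the functional $\psi\mapsto Q(\psi_x)$ is bounded on $W^{1,1}(S\Hb)$ and invariant under the flow. We use the invariance to move $f$ to the top of each geodesic.

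Let $\tau(v)$ be the time coordinate of a non-vertical vector $v\in S\Hb$. The sine of the angle between $v$ and the vertical is $1/\cosh\tau(v)$. So $|\nabla\tau|\lesssim e^{|\tau|}$, and the set $\{|\tau-t|\le1\}$ has measure $O(e^{-d|t|})$ in every fiber. The differential of $a_t$ is $O(e^{|t|})$. Hence, by \eqref{eq:decay}, the two functions
\[\chi(\tau-t)f\quad\text{and}\quad\left(\chi(\tau-t)f\right)\circ a_t=\chi(\tau)\cdot f\circ a_t\]
have norms $O(\lambda^{2n}e^{-(d-1)|t|})$ in $W^{1,1}(S\Hb)$. This is integrable in $t$ because $d\ge2$. Their integrals over $t\in\R$ are $f$ and $\psi=\chi(\tau)If$. Therefore,
\[Q(f_x)=Q(\psi_x)\quad\text{and}\quad\|\psi\|_{W^{1,1}}\lesssim\lambda^{2n}.\]
If $K$ is large, then restricting \eqref{eq:Q} to $[-T,T]^2$ changes $Q(\psi_x)$ by $O(1)$, by Lemma \ref{lemma:conv}. Unfold the remaining integral to $S\Hb$. The factor $r^{2d}$ in Lemma \ref{lemma:factor} cancels the density of the Liouville measure, and we obtain the stated integral. The constants $\av{G_{s,t}}$ contribute $O(T^2|\hat k(0)|^2)=O(T^2)$.
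\end{proof}

\subsection{The square of a wave}
Put $h_-=\lambda^{-17/16}$ and $h_+=\lambda^{-15/16}$, and define
\[A=\int_{h_-}^{h_+}M_hF\,\frac{dh}h.\]
Thus, $A(xu_\xi)$ is the integral of $F$ along the vertical geodesic over $\xi$, between two heights close to $\lambda^{-1}$.

\begin{lemma}[The main term]\label{lemma:square}
As a function of $x\in Y$,
\[\left\|Q(f_x)-2c_0\left(\hat k(D)A(x)\right)^2\right\|_{L^1(Y)}\lesssim\lambda^{2\beta-\delta}.\]
\end{lemma}

\begin{proof}
Fix $|\tau|\le1$, and write
\[\Xi(x;\xi,\eta)=\Gc_\tau(x;\xi,\eta)-2A(xu_\xi)A(xu_\eta).\]
This function also satisfies \eqref{eq:Gc}. By Lemma \ref{lemma:boundary}, it suffices to bound $\iint k(\xi)k(\eta)\Xi\,d\xi d\eta$ in $L^1(Y)$. Put $R_0=\lambda^{-7/8}$. Take a smooth partition of unity in the variable $\eta-\xi$. It consists of one function supported in $\{r\lesssim R_0\}$, one function supported in $\{r\gtrsim\lambda^2\}$, and $O(T)$ functions $\chi_1((\eta-\xi)/R)$ with $R_0\le R\le\lambda^2$. Here, $\chi_1$ is a fixed function supported in $\{\frac12\le|z|\le2\}$.

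\textit{Step 1: The two extreme regions.} By \eqref{eq:decay}, the region $r\gtrsim\lambda^2$ contributes $O(T^2)$. In the region $r\lesssim R_0$, fix $\zeta=\eta-\xi$. By \eqref{eq:Feynman}, the function $\xi\mapsto k(\xi)k(\xi+\zeta)$ is an average over $0<a<1$ of the functions
\[\xi\mapsto\kappa_{a(1-a)|\zeta|^2}(\xi+a\zeta).\]
By \eqref{eq:kappa}, its Fourier transform is $O(\lambda^{d+\beta})$. By \eqref{eq:Gc} and the spectral theorem, the integral over $\xi$ has norm $O(\lambda^{d+\beta}T^2)$ in $L^2(Y)$. Integrating over $\zeta$, we get the bound
\[R_0^d\lambda^{d+\beta}T^2=\lambda^{\beta+d/8}T^2\le\lambda^{2\beta-1/4}T^2.\]
The last inequality holds because $d\ge2$.

\textit{Step 2: A bilinear estimate.} From now on, fix $R\in[R_0,\lambda^2]$ and write $z=(\eta-\xi)/R$. By a family, we mean a smooth map $z\mapsto\Psi_z\in L^2(Y)$ on the annulus $\frac14\le|z|\le4$. Define the seminorm
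\[[\Psi]=\sup_z\ \max_{|\alpha|\le2n}\ \sup_{w\in\R^d}\ (1+|w|)^{-\beta-1}\left\|\hat k(D+w/R)\,\partial_z^\alpha\Psi_z\right\|_{L^2}.\]
We claim that
\begin{equation}\label{eq:bilinear}
\left\|\iint k(\xi)k(\eta)\chi_1(z)\Psi_z(xu_\xi)\Psi'_z(xu_\eta)\,d\xi d\eta\right\|_{L^1(Y)}\lesssim[\Psi][\Psi'].
\end{equation}
Let $\chi_2$ be a cutoff supported in the open annulus and equal to $1$ on the support of $\chi_1$. Write
\[\chi_1(z)\Psi_z=\int e^{iw\cdot z}\tilde\Psi_w\,dw\quad\text{and}\quad\chi_2(z)\Psi'_z=\int e^{iw'\cdot z}\tilde\Psi'_{w'}\,dw'.\]
The variables $\xi$ and $\eta$ separate, and the integral in \eqref{eq:bilinear} becomes
\[\iint\left(\hat k\left(D-\frac{w+w'}R\right)\tilde\Psi_w\right)\left(\hat k\left(D+\frac{w+w'}R\right)\tilde\Psi'_{w'}\right)dwdw'.\]
By the Cauchy--Schwarz inequality and integration by parts in $z$, the $L^1$ norm of the integrand is
\[\lesssim[\Psi][\Psi']\,(1+|w+w'|)^{d+1}(1+|w|)^{-2d-2}(1+|w'|)^{-2d-2}.\]
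This is integrable, which proves \eqref{eq:bilinear}.

\textit{Step 3: Bounds for the seminorm.} Put $\delta_0=b/32$. We use three bounds. In each of them, the hypothesis is required for all $z$ and $|\alpha|\le2n$.
\begin{enumerate}[(a)]
\item If $\|\partial_z^\alpha\Psi_z\|_{L^\infty}\lesssim1$, then $[\Psi]\lesssim\lambda^\beta$.
\item If $\|\partial_z^\alpha\Theta_z\|_{C^n(Y)}\lesssim1$ and $h\ge h_+$, then $[M_h\Theta]\lesssim\lambda^{\beta-\delta_0}$. In particular, $[1]\lesssim\lambda^{\beta-\delta_0}$.
\item If $\Theta_z$ is a function on $S\M$ with mean zero, $\|\partial_z^\alpha\Theta_z\|_{C^1}\lesssim1$, and $h\le h_-$, then $[M_h\Theta]\lesssim\lambda^{\beta-\delta_0}$.
\end{enumerate}
The bound (a) holds because $|\hat k|\lesssim\lambda^\beta$. For (b), \eqref{eq:scale} and \eqref{eq:khat} give
\[\left\|\hat k(D+w/R)M_h\partial_z^\alpha\Theta_z\right\|_{L^2}\lesssim\left(1+\frac{|w|}R+\frac1h\right)^\beta\lesssim(1+|w|)^\beta\lambda^{15\beta/16},\]
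and $\beta/16\ge\delta_0$. For (c), split the spectrum at $|D|=2(1+|w|)\lambda^{33/32}$. Above this threshold, $|D+w/R|\ge\lambda^{33/32}$, so the multiplier is $O(1)$ by \eqref{eq:khat}. By \eqref{eq:scale} and \eqref{eq:low}, the part of $M_h\partial_z^\alpha\Theta_z$ below the threshold has norm $O((1+|w|)^b\lambda^{-b/32})$. Multiplying by $\sup|\hat k|\lesssim\lambda^\beta$ gives (c).

\textit{Step 4: The halves of a geodesic.} Split the time interval $[\tau-T,\tau+T]$ at $0$, that is, at the highest point. Write $T_\pm=T\pm\tau$. For $t\ge0$ and a function $\Phi$ on $Y$, put
\[\Phi^t_z(x)=\Phi\left(x\,m_{|z|}\,\bar u_{e^{-t}z/|z|}\right).\]
By \eqref{eq:frame}, we have $\Phi(x\gamma(\xi,\eta,t))=(M_{Re^{-t}}\Phi^t_z)(xu_\xi)$. If $\|\Phi\|_{C^\ell}\lesssim1$, then for $|\alpha|\le2n$,
\begin{equation}\label{eq:family}
\left\|\partial_z^\alpha\Phi_z^t\right\|_{C^n}\lesssim1\quad\text{and}\quad\left\|\partial_z^\alpha\left(\Phi^t_z-M_{|z|}\Phi\right)\right\|_{C^n}\lesssim e^{-t}.
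\end{equation}
Define the families
\[H^+_z=\int_0^{T_+}M_{Re^{-t}}F^t_z\,dt\quad\text{and}\quad W^+_z=\int_0^{T_+}e^{-2t}M_{Re^{-t}}E^t_z\,dt.\]
Define $H^-$ and $W^-$ in the same way, with $(-z,T_-)$ in place of $(z,T_+)$. We claim that
\begin{equation}\label{eq:small}
\left[H^\pm-A\right]+\left[W^\pm\right]\lesssim T\lambda^{\beta-\delta_0}.
\end{equation}

First consider families $\Theta^t$ with $\|\partial_z^\alpha\Theta^t_z\|_{C^n}\lesssim e^{-t}$. If $Re^{-t}\ge h_+$, then (b) applies to $M_{Re^{-t}}\Theta^t$. Otherwise, $e^{-t}\le h_+/R_0=\lambda^{-1/16}$, and we use (a). In both cases,
\[\left[M_{Re^{-t}}\Theta^t\right]\lesssim\lambda^{\beta-\delta_0}.\]
This proves \eqref{eq:small} for $W^+$. By \eqref{eq:family}, it also allows us to replace $F_z^t$ by $M_{|z|}F$ in $H^+$. Write $h_0=Re^{-T_+}$, and notice that $h_0\le h_-\le h_+\le R$. After this replacement, $H^+_z-A$ equals
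\[\int_{h_0}^{h_-}M_hF\,\frac{dh}h+\int_{h_+}^RM_hF\,\frac{dh}h+\left(M_R-M_{h_0}\right)\int_1^{|z|}M_hF\,\frac{dh}h.\]
Every term is covered by (b) or (c), and the ranges of integration have logarithmic length $O(T)$. The sign $-$ is treated identically. This proves \eqref{eq:small}.

\textit{Step 5: Summation.} In the integral defining $\Gc_\tau$, consider first the part in which both points lie on the half of the geodesic ending at $\xi$. It has the form $\Psi_z(xu_\xi)$, where $\|\partial_z^\alpha\Psi_z\|_{L^\infty}\lesssim T^2$ by \eqref{eq:family}. Apply \eqref{eq:bilinear} with $\Psi'=1$. By (a) and (b), this part contributes $O(T^2\lambda^{2\beta-\delta_0})$. By \eqref{eq:flip}, so does the part in which both points lie on the other half.

If the two points lie on different halves, at distances $s$ and $t$ from the top, then their distance is $s+t$. So the rest of $\Xi$ is
\[2H^+_z(xu_\xi)H^-_z(xu_\eta)-2A(xu_\xi)A(xu_\eta)-\frac12\tr\left(W^+_z(xu_\xi)\,O_z\,W^-_z(xu_\eta)\,O_z^{-1}\right),\]
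where $O_z$ is an orthogonal matrix depending smoothly on $z$. We have $[A]+[H^\pm]\lesssim T\lambda^\beta$ by (a). By \eqref{eq:bilinear} and \eqref{eq:small}, this expression also contributes $O(T^2\lambda^{2\beta-\delta_0})$. Summing over the $O(T)$ values of $R$ and adding Step 1, we obtain $O(T^3\lambda^{2\beta-\delta_0})$. Since $\delta=\delta_0/2$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rough}}
With $s=\lambda^{-1/16}$, we have $A=M_{1/\lambda}\int_s^{1/s}M_hF\,dh/h$. By \eqref{eq:khat}, \eqref{eq:scale} and Lemma \ref{lemma:band},
\[\left\|(\hat k(D)A)^2\right\|_{L^1}=\left\|\hat k(D)A\right\|_{L^2}^2\gtrsim\lambda^{2\beta}\left\|\one_{[\lambda,e\lambda]}(|D|)A\right\|_{L^2}^2=\lambda^{2\beta}\left(\Var(F)+O(\lambda^{-b/16})\right).\]
On the other hand, Lemma \ref{lemma:square}, Lemma \ref{lemma:smooth} and \eqref{eq:fx} give
\[\left\|(\hat k(D)A)^2\right\|_{L^1}\lesssim\lambda^{2\beta-\delta}+\lambda^\beta\|q\|_{C^\ell}+\lambda^{2n}\|\Rc\|_*.\]
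Divide by $\lambda^{2\beta}$, and recall that $\beta\ge\frac12\ge\delta$. This proves the proposition.\qed

\medskip
We apply it in the following form.

\begin{prop}[A gain for the variance]\label{prop:gain}
Let $0<\theta\le\frac12$, and put $\sigma=\delta\theta/(8n)$. There is $s_0$ with the following property. Let $(F,E)$ be admissible, and let $\Pi_*Q=q+\Rc$. Suppose that, for a small $\ve>0$,
\[\|F\|_{C^\ell}+\|E\|_{C^\ell}\lesssim\ve,\quad\|q\|_{H^{s_0}}\lesssim1,\quad\text{and}\quad\|\Rc\|_*\lesssim\ve^{2+\theta}.\]
Then $\Var(F)\lesssim\ve^{2+\sigma}$.
\end{prop}

\begin{proof}
By Lemma \ref{lemma:conv}, $\|\Pi_*Q\|_*\lesssim\ve^2$. So $\|q\|_{H^{-n-2}}\lesssim\|q\|_*\lesssim\ve^2$. If $s_0$ is large, then interpolation and the Sobolev embedding give $\|q\|_{C^\ell}\lesssim\ve^{2-\sigma}$. Apply Proposition \ref{prop:rough} to a fixed multiple of $(F/\ve,E/\ve)$, with $\lambda=\ve^{-\theta/(4n)}$. Since $Q$ is quadratic in $(F,E)$ and $\lambda^{-\delta}=\ve^{2\sigma}$, we get
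\[\ve^{-2}\Var(F)\lesssim\ve^{2\sigma}\left(1+\ve^{-\sigma}\right)+\ve^{\theta/2}\lesssim\ve^\sigma.\qedhere\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Margulis measures}\label{sec:Margulis}
This section proves Theorem \ref{thm:stable}. We may assume that $m\ge\ell+2$ and $\theta\le\frac12$. For a smooth metric $g$ close to $g_0$, write
\[S=g-g_0,\quad\ve=\|S\|_{C^m},\quad\text{and}\quad Z=\Ric_g+d\,g.\]
Objects which carry the index $g$ refer to $g$, and the others refer to $g_0$.

\subsection{Thermodynamic formalism}\label{sec:thermo}
We recall four known facts. The H\"older exponent $\alpha>0$ is fixed and small.

\textit{Analyticity.} The pressure $P$ of the flow $a_t$ is real analytic on $C^\alpha(S\M)$, and its derivative at $V$ is the equilibrium state $\nu_V$; see \cite{BoRu, PP, Co}. Its higher derivatives are the cumulants. At a constant potential, the second derivative is $\Cov$. For smooth $F$ and $f$ with $\av F=0$, the third derivative is
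\begin{equation}\label{eq:third}
P'''(F,F,f)=\iint_{\R^2}\big\langle f\cdot\left(F_sF_t-\av{F_sF_t}\right)\big\rangle\,dsdt;
\end{equation}
see \cite{KS, Da}. Here, the cumulant is written as an absolutely convergent integral by Lemma \ref{lemma:conv}.

For a positive $\varpi\in C^\alpha$, let $\Mc(\varpi,V)$ be the equilibrium state of $V$ for the time-changed flow $X/\varpi$. It is the normalization of $\varpi\,\nu_{\varpi(V-p)}$, where $p\in\R$ solves $P(\varpi(V-p))=0$. Hence, $\Mc$ is an analytic map with values in the dual of $C^\alpha$.

\textit{Structural stability.} There are a homeomorphism $\Psi:S\M\to S^g\M$ and a function $\varpi_g$ such that $\Psi$ conjugates the flow of $X/\varpi_g$ to the geodesic flow $a^g_t$. They depend differentiably on $g$ in the $C^\alpha$ topology \cite{KKPW, Co}. In particular, $\Psi$ is $O(\ve)$-close to the inclusion of $S\M$ in $T\M$, and $\varpi_g=1+O(\ve)$, both in $C^\alpha$.

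\textit{Smoothness of the linear term.} Let $\Cov_g$ be defined as in \eqref{eq:cov}, with the flow and the Liouville measure of $g$. Regard a symmetric $2$-tensor $B$ as the function $v\mapsto B(v,v)$. Guillarmou \cite{Gu} proved that, on such tensors, $\Cov_g$ is the bilinear form of a pseudodifferential operator of order $-1$. Guillarmou--Knieper--Lefeuvre \cite{GKL} proved that this operator depends continuously on $g$, in the Fr\'echet topologies. A function $f$ on $\M$ corresponds to the tensor $fg$. So for each $s$, there is a $C^\infty$-neighborhood of $g_0$ on which
\begin{equation}\label{eq:linear}
\Cov_g(B,f)=\int_\M q_Bf\,d\Vol_{g_0}\quad\text{for }f\in C^\infty(\M),\quad\text{with }\|q_B\|_{H^s}\lesssim\|B\|_{H^s}.
\end{equation}

\textit{Coercivity.} Decompose $B=B^{\rm sol}+\nabla^{\rm sym}\omega$, where $B^{\rm sol}$ is divergence-free and $\omega$ is a $1$-form. If $\av B=0$, then by \cite{GL, GKL},
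\begin{equation}\label{eq:coercive}
\left\|B^{\rm sol}\right\|_{H^{-1/2}}^2\lesssim\Var(B).
\end{equation}

\subsection{The expansion to second order}
Consider the expression
\[-g\left(R_g(w,v)v,w'\right)-g(v,v)g(w,w')+g(v,w)g(v,w').\]
It is a $4$-tensor on $\M$ evaluated at $(w,v,v,w')$. It vanishes for $g=g_0$, so its $C^\ell$ norm is $O(\ve)$. For $v\in S^g\M$, it defines a symmetric endomorphism $E_g(v)$ of the $g$-orthogonal complement of $v$. For $v\in S\M$, it defines in the same way, by means of $g_0$, an endomorphism $E(v)$. Put
\[F_g(v)=\frac12\tr E_g(v)=-\frac12Z(v,v)\quad\text{on }S^g\M,\qquad F(v)=-\frac12\left(Z(v,v)-\av Z\right)\quad\text{on }S\M.\]
Then $(F,E)$ is admissible, and $\|F\|_{C^\ell}+\|E\|_{C^\ell}\lesssim\ve$. Let $Q$ be given by \eqref{eq:Q}.

\begin{lemma}[Expansion of the Margulis measure]\label{lemma:expansion}
For $f\in C^\infty(\M)$,
\[\int_\M f\,d\Pi_*\mu_g=\int_\M f\,d\Vol_g+\Cov_g(F_g,f)+Q(f)+O\left(\ve^{5/2}\|f\|_{C^2}\right).\]
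\end{lemma}

\begin{proof}
\textit{Step 1: The potential.} Write the shape operator of the unstable horospheres of $g$ as $\mathrm{Id}+W$, and let $J=d+\tr W$. The Riccati equation reads
\begin{equation}\label{eq:Riccati}
W'+2W+W^2=E_g.
\end{equation}
The Liouville measure of $g$ is the equilibrium state of $-J$, and $\mu_g$ is that of the constant $-J+\tr W$. Taking the trace in \eqref{eq:Riccati} shows that $\tr W$ is cohomologous to
\[V=F_g-\frac12\tr W^2.\]
So $\mu_g$ is the equilibrium state of $-J+V$.

\textit{Step 2: The term $\tr W^2$.} By comparison with constant curvature, $|W|\lesssim\ve$. Thus, \eqref{eq:Riccati} contracts the relevant solutions at least at the rate $e^{-t}$. Nearby orbits and their parallel frames separate at most at the rate $e^{2t}$. Comparing the solutions along two backward orbits of length $t$, we get
\[|W(v)-W(v')|\lesssim\ve\left(e^{-t}+e^{2t}\dist(v,v')\right)\quad\text{for }t\ge0.\]
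Hence, $\|W\|_{C^{1/3}}\lesssim\ve$. The same bound holds on $S\M$ for
\[W_0=\int_0^\infty e^{-2t}E_{-t}\,dt.\]
In a parallel frame, \eqref{eq:Riccati} gives
\[W(v)=\int_0^\infty e^{-2t}E_g\left(a^g_{-t}v\right)dt+O\left(\ve^2\right).\]
The orbit of $\Psi(v)$ stays $O(\ve)$-close to the orbit of $v$, after a time change with derivative $1+O(\ve)$. The two parallel transports over a time $t$ differ by $O(\ve(1+t))$. So the function $(\tr W^2)\circ\Psi-\tr W_0^2$ is $O(\ve^3)$ in $C^0$. It is also $O(\ve^2)$ in a fixed H\"older norm. Interpolating and decreasing $\alpha$, we obtain
\begin{equation}\label{eq:compare}
\left\|(\tr W^2)\circ\Psi-\tr W_0^2\right\|_{C^\alpha}\lesssim\ve^{5/2}.
\end{equation}
Moreover, in $C^\alpha$, the function $F_g\circ\Psi-F$ is a constant plus $O(\ve^2)$, and $f\circ\Psi-f=O(\ve\|f\|_{C^2})$.

\textit{Step 3: Taylor's formula.} The measures $\Mc(\varpi_g,(-J+tV)\circ\Psi)$ for $t=0$ and $t=1$ are mapped by $\Psi$ to the Liouville measure of $g$ and to $\mu_g$. Test them against $f\circ\Psi$, and expand to second order at $t=0$. Since $V\circ\Psi=O(\ve)$ in $C^\alpha$, the remainder is $O(\ve^3\|f\|_{C^2})$.

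The part of the first derivative which comes from $F_g$ is exactly $\Cov_g(F_g,f)$. The other terms are $O(\ve^2)$. In them, we may replace the base point $(\varpi_g,-J\circ\Psi)$ by $(1,-d)$, which is $O(\ve)$-close to it. Adding a constant to a potential does not change its equilibrium state. So by Step 2, these terms add up to
\[\frac12P'''(F,F,f)-\frac12\Cov\left(\tr W_0^2,f\right)+O\left(\ve^{5/2}\|f\|_{C^2}\right).\]
Finally,
\[\left(\tr W_0^2\right)\circ a_\tau=\iint_{s,t\le\tau}e^{2s+2t-4\tau}\tr(E_sE_t)\,dsdt\quad\text{and}\quad\int_{\max\{s,t\}}^\infty e^{2s+2t-4\tau}\,d\tau=\frac14e^{-2|s-t|}.\]
The estimates in the proof of Lemma \ref{lemma:conv} justify Fubini's theorem in the covariance. Together with \eqref{eq:third}, this identifies the sum of the two terms with $Q(f)$.
\end{proof}

\subsection{The variance controls the metric}
Let $\Bc B=-\Div B+\frac12\nabla\tr B$ be the Bianchi operator of $g_0$. We say that $g$ is normalized if it has the same volume as $g_0$, and if the identity map $(\M,g)\to(\M,g_0)$ is harmonic. These two conditions give
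\begin{equation}\label{eq:gauge}
\int_\M\tr S\,d\Vol_{g_0}=O\left(\ve^2\right)\quad\text{and}\quad\|\Bc S\|_{C^1}=O\left(\ve^2\right).
\end{equation}
At $g_0$ and the identity, the linearized harmonic map operator is $\nabla^*\nabla+d$ up to sign, which is invertible. By the implicit function theorem, a smooth metric which is $C^{N+2}$-close to $g_0$ can therefore be normalized, by a scaling and a smooth diffeomorphism close to the identity. The resulting metric is $C^N$-close to $g_0$.

\begin{lemma}[Lower bound for the variance]\label{lemma:Einstein}
If $g$ is normalized, then $\|S\|_{L^2}\lesssim\Var(F)^{1/2}+\ve^2$.
\end{lemma}

\begin{proof}
Let $B=Z-\av Zg_0$, so that $F(v)=-\frac12B(v,v)$. By the contracted Bianchi identity, the Bianchi operator of $g$ annihilates $Z$. Hence, $\Bc B=O(\ve^2)$ in $C^0$. Write $B=B^{\rm sol}+\nabla^{\rm sym}\omega$. The operator $2\Bc\nabla^{\rm sym}=\nabla^*\nabla+d$ is elliptic and invertible. So
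\[\|\omega\|_{H^{1/2}}\lesssim\left\|\Bc B-\Bc B^{\rm sol}\right\|_{H^{-3/2}}\lesssim\ve^2+\left\|B^{\rm sol}\right\|_{H^{-1/2}}.\]
With \eqref{eq:coercive}, this yields
\begin{equation}\label{eq:B}
\|B\|_{H^{-1/2}}\lesssim\Var(F)^{1/2}+\ve^2.
\end{equation}

The linearization of $g\mapsto\Ric_g+d\,g$ at $g_0$ is $\Lc-\nabla^{\rm sym}\Bc$, where
\[\Lc S=\frac12\nabla^*\nabla S-S+(\tr S)g_0;\]
see Besse \cite[Chapters 1 and 12]{Be}. By \eqref{eq:gauge}, $Z=\Lc S+O(\ve^2)$ in $C^0$. The integral of $\tr\Lc S$ is $d$ times that of $\tr S$. So $\av Z=O(\ve^2)$, and $B=\Lc S+O(\ve^2)$.

It remains to recall that $\Lc$ is invertible, as in Koiso \cite{Ko}. It preserves the multiples of $g_0$ and the trace-free tensors. On the former, $\Lc=\frac12\nabla^*\nabla+d$. On the latter, the Weitzenb\"ock formula gives $\nabla^*\nabla\ge n$, so $\Lc\ge(n-2)/2>0$. Therefore, $\|S\|_{H^{3/2}}\lesssim\|\Lc S\|_{H^{-1/2}}$, and the lemma follows from \eqref{eq:B}.
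\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}
Normalizing $g$ changes $\Lambda$ and the norm $\|\cdot\|_*$ by bounded factors. So assume that $g$ is normalized and that $\ve>0$. We show that
\begin{equation}\label{eq:goal}
\left\|\Pi_*\mu_g-\rho\,d\Vol_g\right\|_*\ge\ve^{2+\theta}
\end{equation}
if $N$ is large and $\ve_0$ is small. Suppose that \eqref{eq:goal} fails. Let $s_0$ and $\sigma$ be as in Proposition \ref{prop:gain}. Define $q$ by
\[\int_\M qf\,d\Vol_{g_0}=\int_\M(\rho-1)f\,d\Vol_g-\Cov_g(F_g,f).\]
By \eqref{eq:linear}, we have $\|q\|_{H^{s_0}}\lesssim\Lambda$ for suitable $N$ and $\ve_0$. By Lemma \ref{lemma:expansion},
\[\left\|\Pi_*Q-q\right\|_*\lesssim\ve^{2+\theta}+\ve^{5/2}\lesssim\ve^{2+\theta}.\]
So Proposition \ref{prop:gain} gives $\Var(F)\lesssim\ve^{2+\sigma}$, and Lemma \ref{lemma:Einstein} gives
\[\|S\|_{L^2}\lesssim\ve^{1+\sigma/2}.\]
On the other hand, $\|S\|_{C^N}\le1$. If $N$ is large in terms of $m$ and $\sigma$, then interpolation gives
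\[\ve^{1+\sigma/4}=\|S\|_{C^m}^{1+\sigma/4}\lesssim\|S\|_{L^2}.\]
These two inequalities are incompatible for small $\ve$. Only the implicit constants depend on $\Lambda$, so $N$ does not. This proves \eqref{eq:goal} and the theorem.\qed

\subsection{The linearized equation}\label{sec:sharp}
We verify the Example in Section \ref{sec:intro}. Let $S\ne0$ be transverse traceless, and let $g=g_0+tS$. Then $Z=tB+O(t^2)$, where $B=\Lc S\ne0$. The tensor $B$ is trace-free by the formula for $\Lc$, and it is divergence-free by the linearized Bianchi identity. So the trace-free Ricci tensor of $g$ has size comparable to $|t|$. It follows that $\|c\,\psi^*g-g_0\|_{C^2}\gtrsim|t|$ for all $c$ and $\psi$. Indeed, if this norm is small, then comparing the volumes shows that $c$ is close to $1$.

Lift $B$ to $\Hb$, and let $r$ be the distance to a point. The Hessian of $\cosh r$ is $(\cosh r)g_0$. Hence, the $1$-form $B(\nabla\cosh r,\cdot)$ is divergence-free. Its flux through a sphere shows that $B(\partial_r,\partial_r)$ has mean zero on every sphere around the point. So $\Cov(B,f)=0$ for every function $f$ on $\M$. By Step 3 of Lemma \ref{lemma:expansion},
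\[\Cov_g(F_g,f)=-\frac t2\Cov(B,f)+O\left(t^2\|f\|_{C^2}\right).\]
Therefore, $\|\Pi_*\mu_g-d\Vol_g\|_*=O(t^2)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equilibrium states}\label{sec:Gibbs}
This section proves Theorem \ref{thm:Gibbs}. The role of the normalization of $g$ is now played by the choice of a good potential in the cohomology class of $F$.

For $F\in C^\infty(S\M)$ with $\av F=0$, the integrals $R_\pm F=\int_0^\infty F\circ a_{\mp t}\,dt$ converge as distributions and depend continuously on $F$. They satisfy
\[XR_\pm F=\pm F\quad\text{and}\quad\left(R_+F+R_-F\right)(\psi)=\Cov(F,\psi).\]
By Guillarmou \cite{Gu}, the wavefront sets of $R_+F$ and $R_-F$ lie in two fixed closed cones $\mathcal C_+$ and $\mathcal C_-$, the annihilators of the weak unstable and the weak stable bundles. Away from the zero section, these cones are disjoint from each other and from the conormal bundle of the fibers of $\Pi$. In particular, $\Pi_*R_\pm F$ is smooth. By the closed graph theorem, it depends continuously on $F$ in the $C^\infty$ topology.

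\begin{lemma}[A good representative]\label{lemma:rep}
There is a linear map $F\mapsto F'$ on the smooth even real functions of mean zero which is continuous in the $C^\infty$ topology and has the following properties. The difference $F-F'$ is a smooth coboundary, and $\|F'\|_{H^{-n-2}}\lesssim\Var(F)^{1/2}$.
\end{lemma}

\begin{proof}
Choose a pseudodifferential operator $L$ of order $0$ on $S\M$ which is microlocally $1$ near $\mathcal C_+$ and $0$ near $\mathcal C_-$. Then $u=(1-L)R_+F-LR_-F$ is smooth. By the closed graph theorem, $F\mapsto u$ is continuous in the $C^\infty$ topology. We have
\[F-Xu=XL\left(R_+F+R_-F\right).\]
Since $\Cov$ is non-negative, the Cauchy--Schwarz inequality gives
\[|\Cov(F,\psi)|\le\Var(F)^{1/2}\Var(\psi)^{1/2}\lesssim\Var(F)^{1/2}\|\psi\|_{C^1}\lesssim\Var(F)^{1/2}\|\psi\|_{H^{n+1}}.\]
So $F-Xu$ satisfies the required bound. Let $F'$ be the even part of its real part. The reversal $v\mapsto-v$ sends $X$ to $-X$, so it preserves the coboundaries. Hence, $F-F'$ is a coboundary.
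\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gibbs}]
We may assume that $\theta\le\frac12$ and $\av F=0$. Replace $F$ by $F'$. This changes neither $\nu_F$ nor $\Var(F)$, and $F$ remains small in any prescribed $C^{N'}$ norm if $N$ is large. Put $\ve=\|F\|_{C^\ell}$, and assume that $\ve>0$. Let $s_0$ and $\sigma$ be as in Proposition \ref{prop:gain}. For large $N'$, Lemma \ref{lemma:rep} and interpolation give
\begin{equation}\label{eq:varlow}
\ve^{2+\sigma/2}\lesssim\Var(F)\lesssim\ve^2.
\end{equation}
Let $Q$ be the quadratic term of the pair $(F,0)$, and let $q=-\Pi_*(R_+F+R_-F)$. Then $\|q\|_{H^{s_0}}\lesssim1$ for large $N'$. By the analyticity of the pressure and \eqref{eq:third},
\[\left\|\Pi_*\nu_F-d\Vol_{g_0}+q-\Pi_*Q\right\|_*\lesssim\ve^3.\]
If $\|\Pi_*\nu_F-d\Vol_{g_0}\|_*\le\ve^{2+\theta}$, then Proposition \ref{prop:gain} gives $\Var(F)\lesssim\ve^{2+\sigma}$. This contradicts \eqref{eq:varlow} for small $\ve$. Therefore,
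\[\left\|\Pi_*\nu_F-d\Vol_{g_0}\right\|_*\ge\ve^{2+\theta}\gtrsim\Var(F)^{1+\theta}.\qedhere\]
\end{proof}

\section*{Use of artificial intelligence}
The arguments and the text of this paper were produced by Claude (Anthropic).

\end{document}
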